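\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}
\newcommand{\rbar}{\bar r}\newcommand{\rhobar}{\bar\rho}\newcommand{\tw}{\widetilde w}
\newcommand{\m}{\mathfrak m}\newcommand{\ft}{\mathfrak t}\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\JH}{JH}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ann}{Ann}
\numberwithin{equation}{subsection}
\newtheorem{ithm}{Theorem}\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
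\newtheorem{lem}[equation]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title[Serre weights without hypotheses on the global image]{Serre weights for unitary groups without hypotheses on the global image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Herzig's conjecture on Serre weights for definite unitary groups of any rank, for modular mod $p$ Galois representations which are semisimple and generic above $p$, with no hypothesis on the global image. In particular, the representation may be globally reducible. The proof places one automorphic lift in a family with large image, built by Shafarevich's method, and shows that this family is modular modulo $p$ by patching complexes of unbounded rank.
\end{abstract}
\maketitle

\section{Introduction}

The weight part of Serre's conjecture predicts that the weights in which a mod $p$ Galois representation $\rbar$ is modular are determined by its restrictions to the decomposition groups above $p$. Emerton, Gee and Herzig \cite{EGH} determined the generic weights for forms of $\mathrm U(3)$, in agreement with the conjecture of \cite{Her}, when $p$ splits completely and $\rbar$ is generic and irreducible at each place above $p$. Le, Le Hung, Levin and Morra extended this to locally semisimple $\rbar$, first in dimension three \cite{LLHLM18,LLHLM20} and then in every dimension \cite{LLHLM23}. In dimension three there are also results for wildly ramified $\rbar$ \cite{LLHLM24} and, in terms of Breuil--M\'ezard cycles, without genericity \cite{BLHL}. These later results are proved by Taylor--Wiles patching at $\rbar$, and they require $\rbar$ to be irreducible, even over the $p$-th cyclotomic extension. We show that for Herzig's conjecture no such assumption is needed.

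Let $F$ be an imaginary CM field with maximal totally real subfield $F^+\neq\Q$, such that the places of $F^+$ above $p$ split in $F$. Let $G_{/F^+}$ be a unitary group in $n$ variables which splits over $F$ and is compact at infinity. For a continuous \emph{semisimple} $\rbar:G_F\to\GL_n(\overline\F_p)$, let $W(\rbar)$ be the set of Serre weights in which the Hecke eigensystem of $\rbar$ occurs on $G$, at some level prime to $p$. This is the definition of \cite[\S7.3]{EGH} with irreducibility omitted. We call $\rbar$ \emph{modular} if $W(\rbar)\neq\varnothing$, and we write $W^?(\rbar)$ for the set predicted in \cite{Her}.

The word \emph{generic} is defined in \S\ref{ss:weights}. For $n=3$ it means $10$-generic. For general $n$ it is a condition of the kind used in \cite{LLHLM23}: the inertial weights avoid a hypersurface that is independent of $p$. Our main theorem is the following.

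\begin{ithm}\label{A}
Suppose that $p$ is unramified in $F$. Let $\rbar:G_F\to\GL_n(\overline\F_p)$ be continuous, semisimple and modular, and suppose that $\rbar|_{G_{F_w}}$ is semisimple and generic for all $w|p$. Then
\[W(\rbar)=W^?(\rbar).\]
Moreover, if $\tau$ is a regular tame type and $\JH(0,\tau)$ meets $W^?(\rbar)$, then $\rbar$ has a strongly irreducible automorphic lift of type $(0,\tau)$.
\end{ithm}

Here \emph{strongly irreducible} means absolutely irreducible on every open subgroup; the notation for types is explained in \S\ref{ss:notation}. The theorem allows $\rbar$ to be a sum of $n$ characters, for example. When $\rbar$ comes from an endoscopic form, the last assertion gives congruences with forms whose base change is cuspidal, in all the expected types.

The inclusion $W(\rbar)\subset W^?(\rbar)$ is a local matter, and it is known \cite{LLHL,LLHLM25} (see also \cite{BGK}). The new assertion is the opposite inclusion. As the introduction of \cite{EGH} explains, lifts to characteristic zero do not by themselves detect all the predicted weights. We use instead the following statement about the special fibres of the local lifting rings $R_p^{\lambda,\tau}$. It allows $p$ to ramify, and it needs only the explicit hypothesis
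\begin{itemize}
\item[(H)] $p>n$, and for all $w|p$ the representation $\rhobar=\rbar|_{G_{F_w}}$ is semisimple and multiplicity free, with $\Hom_{G_{F_w}}(\rhobar,\rhobar(1))=0$.
\end{itemize}

\begin{ithm}\label{B}
Suppose that the semisimple representation $\rbar$ satisfies \textup{(H)} and has a strongly irreducible automorphic lift of type $(\lambda,\tau)$, with $\tau$ regular. Then, for a large enough coefficient field, $\Spec R_p^{\lambda,\tau}$ has an irreducible component with the following property. For every non-closed point $z$ of its special fibre there is a weight $\sigma\in W(\rbar)\cap\JH(\lambda,\tau)$ such that, whenever $\sigma\in\JH(\lambda',\tau')$ with $\tau'$ regular,
\begin{enumerate}
\item $z$ lies in $\Spec R_p^{\lambda',\tau'}$, and
\item $\rbar$ has a strongly irreducible automorphic lift of type $(\lambda',\tau')$.
\end{enumerate}
\end{ithm}

Theorem~\ref{A} is deduced from Theorem~\ref{B} by the method of Le and Le Hung \cite{LLH} (see also \cite{LLHLee}), which passes from weight to weight through outer Jordan--H\"older factors. The local geometry comes from \cite{LLHLM20,LLHLM23}.

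The proof of Theorem~\ref{B} has two parts. The first is Galois-theoretic. We deform the given lift, to any prescribed order, over a finite cover of its local component, in such a way that the image is already large to first order. The number of auxiliary primes must not grow with the order. We first reach a fixed high order by adapting Shafarevich's shrinking argument and Neukirch's use of pairs of primes \cite[\S\S9.5--9.6]{NSW}, and we then apply Newton's method. Auxiliary primes with trivial residual Frobenius, and the division of a lifting argument into two such stages, are familiar from \cite{HR,FKP}.

The second part shows that the limit of these deformations is modular, by a Taylor--Wiles argument at the characteristic zero point. Patching at a point other than the closed one goes back to \cite{SW}. Our argument is closest to \cite{Pan,NT}; for recent modularity theorems in dimension two, see \cite{Tho,DT}. Our auxiliary primes give no bound on the ranks of the spaces of modular forms. The patched module need not be finitely generated, and so its fibres might vanish in characteristic $p$ along a component on which they are generically nonzero. Proposition~\ref{patch} excludes this, using complexes as in \cite{CG} and an ultrafilter as in \cite{Sch}.

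Our results have three limitations. The genericity condition is inherited from \cite{LLHLM20,LLHLM23}, and for $n=3$ it excludes some representations near the walls which \cite{EGH} covers. The tame level is allowed to increase, whereas weight cycling preserves it. Finally, we obtain supports but not multiplicities, and we do not treat representations that are wildly ramified above $p$.

\subsection{The organisation of the paper}
Section~\ref{s:rep} contains the combinatorics of weights. Section~\ref{s:local} recalls the local results that we use, and shows that local conditions can be recognised from global traces. The families are constructed in Section~\ref{s:fam}, and the patching statement is proved abstractly in Section~\ref{s:abs}. Automorphic forms appear in Section~\ref{s:glob}, where we prove Theorems~\ref{B} and~\ref{A}.

\subsection{Notation and terminology}\label{ss:notation}
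Throughout, $p>n\ge2$. For each place $v|p$ of $F^+$ we fix $\tilde v|v$ in $F$, and we put $K=\prod_{v|p}\GL_n(\cO_{F_{\tilde v}})$. We write $G_v$ for a decomposition group of $F^+$ at $v$, and $G_\Sigma$ for the Galois group of the maximal extension of $F^+$ unramified outside $\Sigma$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$; this is opposite to \cite{EGH}.

The field $E/\Q_p$ is finite and is enlarged when necessary. It has integers $\cO$, uniformiser $\varpi$ and residue field $\F$. A \emph{coefficient ring} is a complete local noetherian $\cO$-algebra with residue field $\F$, and $\m$ denotes its maximal ideal. \emph{Strict} conjugation is conjugation by $1+\Mat_n(\m)$. Representations and cochains are continuous.

A \emph{tame type} $\tau$ is a collection of $n$-dimensional tame inertial types $\tau_v$ for $v|p$. It is \emph{regular} if each $\tau_v$ is multiplicity free. Let $\sigma(\tau)$ be the corresponding Deligne--Lusztig representation of $K$. For a dominant weight $\lambda$, with algebraic representation $V_\lambda$, let $V(\lambda,\tau)$ be a $K$-stable lattice in $V_\lambda\otimes\sigma(\tau)$, and let $\JH(\lambda,\tau)$ be the set of constituents of its reduction. A representation of $G_v$ \emph{has type} $(\lambda,\tau)$ if it is potentially semistable with inertial type $\tau_v$ and Hodge--Tate weights $\lambda+\eta$, where $\eta=(n-1,\dots,0)$ in each embedding. For regular $\tau$ it is then potentially crystalline.

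\section{Representation theory}\label{s:rep}
In this section $p$ is unramified in $F$ and $\rbar$ is semisimple at the places above $p$. We recall the description of $W^?(\rbar)$, and two properties of outer factors due to Le and Le Hung.

\subsection{Weights and types}\label{ss:weights}
We use the notation of \cite[\S2]{LLH}. Thus $X^*=(\Z^n)^{\Hom(F^+,E)}$, with Weyl group $W$, longest element $w_0$ and $W$-invariants $X^0$. In $\widetilde W=X^*\rtimes W$ we have the subsets $\widetilde W^+\supset\widetilde W_1$ of elements taking the base alcove to a dominant, respectively restricted, alcove. We also have the order $\uparrow$ and the element $\tw_h=w_0t_{-\eta}$. An element $x=t_{\mu+\eta}s$ defines a tame type $\tau(x)$. It is \emph{$m$-generic} if $m<\langle\mu+\eta,\alpha^\vee\rangle<p-m$ for all positive roots $\alpha$.

We say that $\rbar$ is \emph{generic} above $p$ if its restrictions to inertia are the reduction of $\tau(y)$, for some $y=t_{\mu+\eta}s$ of the following kind. If $n=3$, then $y$ is $10$-generic. Otherwise $y$ is $8n$-generic and $\Pi_n(\mu_j)\not\equiv0\bmod p$ for every embedding $j$. Here $\Pi_n\in\Z[X_1,\dots,X_n]$ is a nonzero polynomial depending only on $n$, which is specified in the proof of Theorem~\ref{local}. We assume this for the rest of the section, and fix $y$.

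Let $F_{(\tw,\omega)}$ denote the Serre weight with lowest alcove presentation $(\tw,\omega)$. By \cite[Prop.~2.6.2]{LLHLM23}, the set $W^?(\rbar)$ consists of the weights
\begin{equation}\label{pred}
\sigma(\tw,\tw_1)=F_{(\tw,\,y\tw_1^{-1}(0))},\qquad \tw\in\widetilde W_1,\quad\tw_1\in\widetilde W^+,\quad\tw_1\uparrow\tw .
\end{equation}
These depend only on the pair $(\tw,\tw_1)$ modulo $X^0$, and there are finitely many such classes. The \emph{outer factors} of $\tau(x)$ are the elements
\[F_{(\tw,\,x(\tw_h\tw)^{-1}(0))}\in\JH(0,\tau(x)),\qquad\tw\in\widetilde W_1.\]
Call a type \emph{relevant} if it has an outer factor in $W^?(\rbar)$. It is then $\tau(x)$ with $x\in y\tw_1^{-1}W\tw_h\tw$ for a pair as in \eqref{pred}. So the components of $y^{-1}x$ lie in a finite set depending only on $n$, and $x$ is $(m-2n+2)$-generic if $y$ is $m$-generic. In particular, relevant types are regular.

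\subsection{Outer factors}
The first property is a case of \cite[Prop.~2.4.17]{LLH}.

\begin{prop}\label{isolate}
Let $\tau$ be relevant, let $\sigma$ be an outer factor of $\tau$, and let $\kappa\in\JH(0,\tau)\cap W^?(\rbar)$. If $\sigma\in\JH(0,\tau')$ for every $\tau'$ of which $\kappa$ is an outer factor, then $\kappa=\sigma$.
\end{prop}

Call two elements of $W^?(\rbar)$ \emph{adjacent} if they are outer factors of a common type. The second property is also from \cite{LLH}; we include a proof in the form that we need.

\begin{prop}\label{connect}
Any two elements of $W^?(\rbar)$ are joined by a chain of adjacent elements.
\end{prop}
\begin{proof}
Take a pair as in \eqref{pred} and a simple root $\beta$. Put $\alpha=-w_0\beta$, and choose $\nu\in X^*$ with $t_\nu s_\alpha\tw_h\tw\in\widetilde W_1$. Then $\langle\nu,\alpha^\vee\rangle=1$, so
\[u:=\tw_h^{-1}t_\nu s_\alpha\tw_h=s_\beta t_{w_0\nu},\qquad \tw':=u\tw\in\widetilde W_1 .\]
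Let $\tw_1'$ be the element of $Wu\tw_1$ lying in $\widetilde W^+$. By \cite[Lemma~2.2.4]{LLH} we have $t_\nu w_0\tw_1\le w_0\tw'$ in the Bruhat order, which says that $\tw_1'\uparrow\tw'$. Both $\sigma(\tw,\tw_1)$ and $\sigma(\tw',\tw_1')$ are outer factors of $\tau(y\tw_1^{-1}w_0s_\alpha\tw_h\tw)$. We call the passage from the first pair to the second a \emph{move}.

Fix $x_0$ in the base alcove. A move does not increase the Euclidean distance from $\tw(x_0)$ to $\tw_1(x_0)$, and it decreases this distance unless $u\tw_1\in\widetilde W^+$. Among the pairs obtainable by moves from a given one, take $(\tw,\tw_1)$ with minimal distance. Since the $s_\beta$ generate $W$, every $u\in\widetilde W$ with $u\tw\in\widetilde W_1$ then satisfies $u\tw_1\in\widetilde W^+$. Every root $\gamma$ is conjugate to a simple root, so
\[\langle\tw_1(x_0),\gamma^\vee\rangle>\lfloor\langle\tw(x_0),\gamma^\vee\rangle\rfloor .\]
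Applying this to $\pm\gamma$ shows that the two points lie in the same alcove, whence $\tw_1=\tw$. Finally, the moves are transitive on the pairs $(\tw,\tw)$ modulo $X^0$.
\end{proof}

\section{Local deformation rings}\label{s:local}
For $v|p$ let $R_v$ be the universal lifting ring of $\rhobar_v=\rbar|_{G_{F_{\tilde v}}}$. For regular $\tau$, let $R_v^{\lambda,\tau}$ be its reduced $\cO$-flat quotient whose $\overline\Z_p$-points are the lifts of type $(\lambda,\tau)$. It is stable under strict conjugation. Its generic fibre, if nonempty, is regular of dimension $n^2+[F_{\tilde v}:\Q_p]\binom n2$ \cite[Thm.~3.3.8]{Kis}. We write $R_p$ and $R_p^{\lambda,\tau}$ for the completed tensor products over $v|p$.

\subsection{The generic case}
\begin{thm}[Le--Le Hung--Levin--Morra]\label{local}
Suppose that $p$ is unramified in $F$, and that $\rbar$ is semisimple and generic above $p$.
\begin{enumerate}
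\item If $\tau$ is relevant, then $\Spec R_p^{0,\tau}$ is irreducible for all large $E$.
\item For each $\sigma\in W^?(\rbar)$ there is a non-closed point $z_\sigma\in\Spec R_p/\varpi$ such that, for relevant $\tau$, we have $z_\sigma\in\Spec R_p^{0,\tau}$ if and only if $\sigma\in\JH(0,\tau)$.
\item Let $\sigma$ be a Serre weight. If the $\rhobar_v$ have lifts of type $(0,\tau)$ for every tame $\tau$ with $\sigma\in\JH(0,\tau)$, then $\sigma\in W^?(\rbar)$.
\end{enumerate}
\end{thm}
\begin{proof}
It suffices to consider one place at a time (for (i), use \cite[Lemma~3.3]{BLGHT}). Part (iii) is \cite[Thm.~6.1]{LLHLM25}. For $n=3$, parts (i) and (ii) are \cite[Thm.~3.5.3, Prop.~3.6.1]{LLHLM20}.

For general $n$, part (i) is \cite[Thm.~7.3.2]{LLHLM23}. By \cite[Thm.~7.4.2]{LLHLM23}, the reduced special fibre of the stack of representations of type $(0,\tau)$ is the union of the components $\mathcal C_\sigma$ of the Emerton--Gee stack with $\sigma\in\JH(0,\tau)$. By \cite[Prop.~7.4.7]{LLHLM23}, $\rhobar_v$ lies on $\mathcal C_\sigma$ when $\sigma$ is predicted. We take for $z_\sigma$ a generic point of the pullback of $\mathcal C_\sigma$ to the lifting ring. These results require certain polynomials to be nonzero modulo $p$ at the parameters of $\tau$ and $\sigma$. Those parameters differ from $\mu$ by elements of a finite set, and we let $\Pi_n$ be the product of the corresponding translates of the polynomials.
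\end{proof}

Genericity implies (H). Indeed, the ratio of two of the $n$ inertial characters of $\rhobar_v$ is a fundamental character of some niveau $f$, raised to a power $\sum_{j<f}d_jp^j$ with $2<|d_j|<p-2$. For $\epsilon\in\{0,1\}$, the integer $\sum(d_j-\epsilon)p^j$ is nonzero and has absolute value less than $p^f-1$. So the ratio is neither trivial nor cyclotomic.

\subsection{Recognising local conditions from traces}
Assume (H), and fix $v|p$ and $(\lambda,\tau)$ with $\tau$ regular. Fix a surjection $\Phi_v\to G_v$ from a free profinite group of finite rank. Let $\Phi^0$ be a topologically finitely generated profinite group with a representation $\rbar:\Phi^0\to\GL_n(\F)$. The universal deformation ring $P$ of the pseudocharacter $\tr\rbar$ is a coefficient ring \cite[\S3]{Che}, topologically generated by traces. Let $\mathcal H$ be the profinite set of homomorphisms $j:\Phi_v\to\Phi^0$ with $\rbar\circ j=\rhobar_v$.

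\begin{lem}\label{traces}
Let $r$ be a lift of $\rbar$ to a coefficient ring $B$ which is a domain, and suppose that $r$ is absolutely irreducible over the fraction field. Let $j\in\mathcal H$. Suppose that $r\circ j$ factors through $G_v$, but that the map $R_v\to B$ does not factor through $R_v^{\lambda,\tau}$. Then there is a continuous map $\Theta:\mathcal H\to P$ such that
\begin{enumerate}
\item $\Theta(j)$ is nonzero at $r$, and
\item for all $j'\in\mathcal H$, the element $\Theta(j')$ vanishes at every $\overline\Z_p$-lift $r'$ of $\rbar$ for which $r'\circ j'$ is a representation of $G_v$ of type $(\lambda,\tau)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $\rhobar_v$ is block diagonal, with distinct absolutely irreducible blocks. Its image $\Delta$ has order prime to $p$, as $p>n$. All its lifts factor through a quotient $G'\rtimes\Delta$ of $G_v$, with $G'$ a pro-$p$ group having finitely many generators $g_l$. Fix a block diagonal lift of $\Delta$ to $\GL_n(\cO)$, and call a lift $\rho$ of $\rhobar_v$ \emph{adapted} if it has this restriction to $\Delta$. Every lift is strictly conjugate to an adapted one, so we may assume that $r\circ j$ and $r'\circ j'$ are adapted. If $a$ and $b$ are indices in the same block, then the matrix unit $e_{ab}$ is the image of an element of $\cO[\Delta]$. We lift these elements and the $g_l$ to $\cO[\Phi_v]$.

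Let $X$ denote the entries of the matrices $\rho(g_l)-1$. Let $I\subset\cO[[X]]$ be the ideal of series vanishing at all adapted $\overline\Z_p$-lifts of type $(\lambda,\tau)$. By hypothesis, some $f\in I$ is nonzero at $r\circ j$. The torus $Z$ of block scalar matrices acts on $X$ by conjugation, and $Z(\overline\Z_p)$ preserves this set of lifts. A convergent Laurent series vanishing on $Z(\overline\Z_p)$ is zero, so the $Z$-homogeneous parts of $f$ lie in $I$. We may therefore take $f$ to be homogeneous.

By irreducibility, for all $a,b$ there is $h_{ab}\in\Phi^0$ with $r(h_{ab})_{ab}\neq0$. Choose a monomial $Y$ in these entries such that $fY$ has weight zero. Then $fY$ is nonzero at $r$. A monomial of weight zero is a product of cycles of length $k\le n$,
\[A^{(1)}_{a_1b_1}\cdots A^{(k)}_{a_kb_k}=\tr\big(A^{(1)}e_{b_1a_2}A^{(2)}\cdots A^{(k)}e_{b_ka_1}\big),\]
where $b_i$ and $a_{i+1}$ lie in the same block, cyclically. In each monomial of $fY$, replace every cycle by the universal trace of the element of $\cO[\Phi^0]$ that it defines via $j'$. All but boundedly many cycles of a monomial involve some $g_l-1$, and these have trace in $\m_P$. So the resulting series converges uniformly in $j'$, and its sum $\Theta(j')$ has the required properties.
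\end{proof}

\section{Families of Galois representations}\label{s:fam}
Let $\cG_n$ be the group of \cite[\S2.1]{CHT}. All $\cG_n$-valued representations will have multiplier $\varepsilon^{n-1}\delta_{F/F^+}^n$, and their restrictions to $G_F$ are viewed in $\GL_n$. Let $S$ be a finite set of places of $F^+$ containing those above $p\infty$ and those ramified in $F$. Fix $r_0:G_S\to\cG_n(\cO)$, with reduction $\rbar_0$, and put $\fg=\ad\rbar_0=\Mat_n(\F)$. In this section we assume that
\[H^0(G_{F^+},\fg(1))=0\quad\text{and}\quad r_0|_{G_{F(\mu_{p^\infty})}}\text{ is absolutely irreducible over }E.\]
The goal is Theorem~\ref{family}. The word \emph{bounded} will mean bounded independently of the integer $M$.

\subsection{Galois cohomology}
Let $B$ be a coefficient ring with $\m^M=0$, and let $\Sigma\supset S$ be finite. Call a place $q\notin S$ \emph{$M$-split} if it splits completely in $F(\mu_{p^M})$. At such a place we choose a Frobenius element $\phi_q$ and a generator $\gamma_q$ of pro-$p$ tame inertia. The group $1+\Mat_n(\m)$ is killed by $p^M$. Hence a lift of $\rbar_0|_{G_q}$ to $B$ is just a pair of commuting matrices lifting $(\rbar_0(\phi_q),1)$.

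Let $I\subset B$ be an ideal with $I^2=0$. Let $r:G_\Sigma\to\cG_n(B/I)$ lift $\rbar_0$, and choose lifts $r_v$ of $r|_{G_v}$ to $B$ for the finite $v\in\Sigma$. Put $X=\Mat_n(I)$, with the adjoint action. Its Cartier dual is $X^*=\Mat_n(I^\vee)(1)$, where $I^\vee$ is the Pontryagin dual. A set-theoretic lift of $r$ gives a $2$-cocycle, which the $r_v$ trivialise locally, and hence a class in $H^2_c(G_\Sigma,X)$. By Poitou--Tate duality \cite[\S5.4]{Nek}, this class is a linear form $o$ on $H^1(G_\Sigma,X^*)$, which we call the \emph{obstruction}. It is functorial in $(B,I)$. Its values do not change if we add to $\Sigma$ places with unramified $r_v$.

\begin{lem}\label{obs}
Let $Q\subset\Sigma$ consist of $M$-split places at which $X$ is unramified, and choose subgroups $X_q\subset X^{\phi_q}$ for $q\in Q$. Suppose that $o(\psi)=0$ whenever $\psi$ is unramified at $Q$ and $\psi(\phi_q)\perp X_q$ for all $q\in Q$. Then $r$ has a lift $G_\Sigma\to\cG_n(B)$ which is strictly conjugate to $r_v$ at $v\in\Sigma\smallsetminus Q$, and at $q\in Q$ to $(1+\xi_q)r_q$ for a cocycle $\xi_q$ with $\xi_q(\gamma_q)\in X_q$.
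\end{lem}
\begin{proof}
The obstruction vanishes exactly when there is a lift which is locally $X$-conjugate to the $r_v$. Twisting $r_q$ by $\xi_q$ changes $o$ by the local Tate pairing with $\xi_q$. The annihilator of $\{\xi:\xi(\gamma_q)\in X_q\}$ consists of the unramified classes $\psi$ with $\psi(\phi_q)\perp X_q$. So the hypothesis says that $o$ can be cancelled by such twists.
\end{proof}

\begin{lem}\label{exact}
Let $r:G_\Sigma\to\cG_n(B)$ lift $\rbar_0$. The functor $J\mapsto H^1(G_\Sigma,\Mat_n(J)(1))$ on finite $B$-modules is left exact. The length of this group is bounded in terms of $\#\Sigma$ and the length of $J$. Restriction to $G_{F(\mu_{p^M})}$ is injective on it.
\end{lem}
\begin{proof}
By d\'evissage, $\Mat_n(J)(1)$ has no invariants, which gives the first claim. The second reduces to $J=\F$, where each new place adds at most $n^2$ to the dimension. For the third, $\Gal(F(\mu_{p^M})/F^+)$ is abelian. A finite $p$-primary module for a finite abelian group with no invariants has no invariants under the prime-to-$p$ part of the group, and so it has no cohomology.
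\end{proof}

The next lemma is a quantitative form of an argument of Carayol \cite{Cyl}.

\begin{lem}\label{carayol}
Let $H\subset H'$ be groups, $g_0\in H'$, and $r:H'\to\GL_n(B)$. Let $\mathfrak c$ be an ideal such that the $B$-span $\mathcal E$ of $r(H)$ contains $\Mat_n(\mathfrak c)$. Let $J$ be a $B$-module, and let $\psi:H'\to\Mat_n(J)$ be a cocycle with $\tr(\psi(g)r(g))=0$ for all $g\in g_0H$. Then $\mathfrak c^2$ kills the class of $\psi|_H$.
\end{lem}
\begin{proof}
The map $D(g)=\psi(g)r(g)$ extends to a derivation of $B[H']$. If $u,z\in B[H]$ and $r(z)=0$, then $0=\tr D(g_0uz)=\tr(r(g_0u)D(z))$. Thus $\mathfrak cD(z)=0$. So for $a,b\in\mathfrak c$, the map $aD$ induces a derivation $D'$ of $\mathcal E$. Put $Y=\sum_iD'(be_{i1})e_{1i}$. For $x\in\mathcal E$, computing $\sum_iD'(x\,be_{i1})e_{1i}$ by the Leibniz rule and by linearity gives $bD'(x)+xY=Yx$. Hence $ab\,\psi(h)=Y-r(h)Yr(h)^{-1}$ for $h\in H$.
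\end{proof}

The last lemma adapts the proof of \cite[Thm.~9.5.9]{NSW}.

\begin{lem}\label{pairs}
Let $L/F^+$ be a finite Galois extension, unramified outside $S$, with $\mu_p\subset L$. Let $X$ be a finite $\F_p[\Gal(L/F^+)]$-module. There is a cocycle $\xi:G_{F^+}\to X$ with $\xi(G_L)=X$ whose class is trivial at $S$ and is ramified at no more than $2\dim X$ places. Each of these places $v$ splits completely in $L$, and $\xi(G_v)$ is cyclic.
\end{lem}
\begin{proof}
By the Chebotarev theorem for ray class fields, we can choose prime elements $\pi_1,\pi_2,\dots$ of $L$ as follows. They lie above distinct places outside $S$ that split completely in $L$. They are $p$-th powers at all places above $S$. Finally,
\[\pi_j\equiv\pi_i^{-1}\bmod g\pi_i\qquad(i<j,\ 1\neq g\in\Gal(L/F^+)).\]
For some $i<j$, the $p$-th power residue symbols satisfy $\big(\frac{\pi_i}{g\pi_i}\big)=\big(\frac{\pi_j}{g\pi_j}\big)$ for all $g\neq1$. For such $g$ we have $g\pi_j\equiv g\pi_i^{-1}\bmod\pi_i$, so reciprocity gives
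\[\Big(\frac{\pi_i}{g\pi_j}\Big)=\Big(\frac{g\pi_j}{\pi_i}\Big)=\Big(\frac{g\pi_i}{\pi_i}\Big)^{-1}=\Big(\frac{\pi_i}{g\pi_i}\Big)^{-1}=\Big(\frac{\pi_j}{g\pi_j}\Big)^{-1}.\]
Thus $\pi_i\pi_j$ is a $p$-th power at $g\pi_i$ and at $g\pi_j$ for all $g\neq1$. Let $\chi:G_L\to\F_p$ be its Kummer character, and let $0\ne x\in X$. By the double coset formula, the corestriction of $\chi x$ to $F^+$ is trivial at $S$. It is ramified exactly at the two places below $\pi_i$ and $\pi_j$, where its image is $\F_px$.

Now let $x$ run through a basis of $X$. At each stage, enlarge $L$ so as to split the classes already constructed, and add their ramified places to $S$. Each class is then trivial wherever another one ramifies, and we let $\xi$ be the sum.
\end{proof}

\subsection{Approximate families}
Let $M$ be large, and let $L$ be the field cut out by $r_0\bmod\varpi^M$ and $\mu_{p^M}$. Put $B_m=\cO[[t_1,\dots,t_m]]/\m^M$ and $\ft=(t_1,\dots,t_m)$. For $j\geq1$, an \emph{$(m,j)$-solution} consists of a finite set $T$ of places outside $S$ that split completely in $L$, and a representation $r:G_{S\cup T}\to\cG_n(B_m/\ft\m^j)$, such that:
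\begin{itemize}
\item[(a)] $r\equiv r_0\bmod\ft$, and $r|_{G_v}$ is strictly conjugate to $r_0|_{G_v}$ for finite $v\in S$;
\item[(b)] writing $r\equiv(1+\sum t_i\xi_i)r_0\bmod\ft\m$, the map $\xi=(\xi_i):G_L\to\fg^m$ is onto;
\item[(c)] for $v\in T$, the representation $r|_{G_v}$ lifts to $G_v\to1+\Mat_n(\ft B_m)$.
\end{itemize}

\begin{prop}\label{approx}
For fixed $m$ and $j$, there are $(m,j)$-solutions with $\#T$ bounded.
\end{prop}
\begin{proof}
For $j=1$, apply Lemma~\ref{pairs} to $\fg^m$. Condition (c) holds because, at an $M$-split place, every character $G_v\to\Z/p$ lifts to $\Z/p^M$.

Suppose that the result holds for $j$ and all $m$. Fix $m$, and take an $(m',j)$-solution $(T,r')$, where $m'$ will be chosen below. Put $\Sigma=S\cup T$ and $I_m=\ft\m^jB_m/\ft\m^{j+1}B_m$. Conditions (a) and (c) provide local lifts of $r'$. The obstruction to lifting along $I_{m'}$ can be viewed as a linear map $o':H^1(G_\Sigma,\fg(1))\to I_{m'}$.

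Let $u=(u_{il})$ be an $m'\times m$ matrix over $\F_p$. Lift it to $\Z_p$, and let $u_*$ be the substitution $t_i\mapsto\sum_lu_{il}t_l$. If $u$ has rank $m$, then $r=u_*r'$ is an $(m,j)$-solution, with $\xi_l=\sum_iu_{il}\xi_i'$ and obstruction $o=u_*o'$. Consider the equations
\[u_*o'(\psi)=0,\qquad\sum_iu_{il}\,u_*o'(\Psi\circ\xi_i')=0,\]
where $\psi\in H^1(G_S,\fg(1))$, $\Psi\in\Hom_{\F_p[G_{F^+}]}(\fg,\fg(1))$ and $1\le l\le m$. In coordinates, these are polynomial equations over $\F_p$ in the $u_{il}$, of degree at most $j+2$ and without constant term. The sum of their degrees has a bound $D$ independent of $m'$ and $M$. Take $m'=D+m+1$. By Warning's theorem there are at least $p^{mm'-D}$ solutions, whereas at most $p^{m+m'(m-1)}$ matrices have rank less than $m$. So we may fix a solution $u$ of rank $m$.

Let $H\subset G_L$ be the kernel of $\xi|_{G_L}$. A class in $H^1(G_\Sigma,\fg(1))$ which vanishes on $H$ agrees on $G_L$ with some $\sum_l\Psi_l\circ\xi_l$. The difference is inflated from $\Gal(L/F^+)$, so it lies in $H^1(G_S,\fg(1))$. Therefore $o$ kills every class that vanishes on $H$.

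Put $X=\Mat_n(I_m)$, and for $g\in G_L$ put $X_g=\m^j\cdot\sum_lt_l\xi_l(g)\subset X$. By (b), these subgroups generate $X$. Suppose that $\psi\in H^1(G_\Sigma,X^*)$ and $\psi(h)\neq0$ for some $h\in H$. Choose $g$ with $\psi(h)\not\perp X_g=X_{hg}$. Then $\psi(g)\not\perp X_g$ or $\psi(hg)\not\perp X_{hg}$. By Chebotarev and Lemma~\ref{exact}, there is thus a set $Q$ of boundedly many new places, split completely in $L$, such that the conditions $\psi(\phi_q)\perp X_{\phi_q}$ for $q\in Q$ force $\psi|_H=0$.

Apply Lemma~\ref{obs} to $\Sigma\cup Q$, with unramified local lifts at $Q$. We obtain a lift of $r$ modulo $\ft\m^{j+1}$, again denoted $r$. It satisfies (a), (b), and (c) at $T$. At $q\in Q$ it satisfies
\[r(\gamma_q)=1+a_q(r(\phi_q)-1),\qquad a_q\in\m^j .\]
Lifting $r(\phi_q)$ arbitrarily and using this formula gives a commuting pair over $B_m$. So (c) holds at $Q$ as well.
\end{proof}

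\subsection{Families of arbitrary order}
Let $A_1$ be a coefficient ring, and let $z_1,\dots,z_m$ generate the kernel of an $\cO$-algebra map $A_1\to\cO$. For finite $v\in S$, let $\rho_v:G_v\to\cG_n(A_1)$ specialise to $r_0|_{G_v}$ under this map.

\begin{thm}\label{family}
There is an integer $N$ with the following property. Put $A=A_1[t_1,\dots,t_m]/(t_i^N-z_i)$ and $\ft=(t_1,\dots,t_m)$. For every $M$ there are a set $T_M$ of boundedly many $M$-split places and a representation $r_M:G_{S\cup T_M}\to\cG_n(A/\m^M)$ such that
\begin{enumerate}
\item $r_M\equiv r_0\bmod\ft$, and $r_M|_{G_v}$ is strictly conjugate to $\rho_v$ for finite $v\in S$;
\item for all $X_i\in\Mat_n(\F)$ there is $g\in G_F$ with $r_M(g)\equiv1+\sum t_iX_i\bmod\ft\m$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose $c_0\ge1$ such that the $\cO$-span of $r_0(G_{F(\mu_{p^\infty})})$ contains $\varpi^{c_0}\Mat_n(\cO)$. Put $c=2c_0$ and $N=2c+2$. We may assume that $M$ is large, and we replace $A$ by $A/\m^M$, which is a quotient of $B_m$.

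Proposition~\ref{approx} gives $r:G_{S\cup T}\to\cG_n(A/\ft\m^{2c+1})$ satisfying (ii). It satisfies (i) because $\rho_v\equiv r_0\bmod\ft^N$. For $v\in T$, let $\rho_v$ be the lift to $A$ given by (c).

Put $B=A/\m^{c+1}$ and $H=G_{F(\mu_{p^M})}$. By (b) and Nakayama's lemma, the $B$-span of $r(H)$ contains $\Mat_n(\ft B)$. Hence it contains $\Mat_n(\m^{c_0}B)$. By Lemmas~\ref{exact} and~\ref{carayol} and Chebotarev, there is a set $Q$ of boundedly many $M$-split places outside $T$ such that, for $J=B^\vee$,
\begin{equation}\label{kill}
\psi\in H^1(G_{S\cup T},\Mat_n(J)(1)),\ \ \tr(\psi(\phi_q)r(\phi_q))=0\ \ (q\in Q)\quad\Longrightarrow\quad\m^c\psi=0 .
\end{equation}
Every finite $B$-module embeds in a power of $B^\vee$. By left exactness, \eqref{kill} therefore holds for all finite $J$, and any such $\psi$ comes from $\Mat_n(J[\m^c])(1)$.

We now construct, for each $j\ge2c+1$, a representation $r^{(j)}:G_{S\cup T\cup Q}\to\cG_n(A/\ft\m^j)$. It will be congruent to $r$ modulo $\ft\m^{c+1}$, be strictly conjugate to $\rho_v$ at $S\cup T$, and satisfy
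\begin{equation}\label{surgery}
r^{(j)}(\gamma_q)=1+a_q\,r^{(j)}(\phi_q)\quad\text{for some }a_q\in\ft\m^{c+1}\qquad(q\in Q).
\end{equation}
Start with $r^{(2c+1)}=r$. Given $r^{(j)}$, lift its local restrictions to $A/\ft\m^{j+1}$, using conjugates of $\rho_v$ at $S\cup T$ and \eqref{surgery} at $Q$. The ideal $I=\ft\m^{j-c}/\ft\m^{j+1}$ has square zero and is a $B$-module. Let $o$ be the obstruction to lifting $r^{(j)}\bmod\ft\m^{j-c}$ along $I$.

The representation $r^{(j)}$ solves this lifting problem modulo $\m^cI$. So $o$ kills the classes coming from $\Mat_n(I^\vee[\m^c])(1)$. By \eqref{kill}, Lemma~\ref{obs} applies with $X_q=I\cdot r(\phi_q)$, and it produces $r^{(j+1)}$. The relation \eqref{surgery} persists, with $a_q$ changed by an element of $I$, because $a_qI=0$. Finally, put $T_M=T\cup Q$ and $r_M=r^{(M)}$.
\end{proof}

\section{Abstract framework}\label{s:abs}
This section contains the commutative algebra that replaces the usual patching argument.

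\subsection{Limits}
Fix a non-principal ultrafilter on the positive integers; \emph{almost all} refers to it. Every sequence in a profinite set has a limit along the ultrafilter. For subsets $Y_M$, let $\lim Y_M$ be the set of limits of sequences $y_M\in Y_M$. A limit of ideals in a coefficient ring is an ideal. In a topologically finitely generated profinite group, a limit of closed normal subgroups $Y_M$ is a closed normal subgroup, and any open subgroup containing it contains almost all the $Y_M$.

\subsection{Patching without a bound on the ranks}
Let $\Lambda=\cO[[s_1,\dots,s_d]]$, and let $\Lambda\to P$ be a map of coefficient rings. Let $\fp\ni s_1,\dots,s_d$ be the kernel of an $\cO$-algebra map $P\to\cO$. Let $N_M$ be $P$-modules, finite over $\cO$, which satisfy the following two axioms.
\begin{itemize}
\item[(P1)] Each $N_M$ has $P/\fp$ as a quotient.
\item[(P2)] For each $k$, the module $N_M/\m_\Lambda^kN_M$ is free over $\Lambda/\m_\Lambda^k$ for all large $M$.
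\end{itemize}
Put $\fa=\lim\Ann_PN_M$ and $\bar\fa=\lim\Ann_P(N_M/\varpi)$.

\begin{prop}\label{patch}
Suppose that $\dim(P/\fa)_\fp\le d$. Then there is a prime $\fq$ with $\fa\subset\fq\subset\fp$ and $\dim(P/\fq)_\fp=d$ such that every prime containing $\fq$ and $\varpi$ contains $\bar\fa$.
\end{prop}
\begin{proof}
We may replace $P$ by $\Lambda[[x_1,\dots,x_e]]$, with $\fp=(s_i,x_j)$. Choose $k_M\to\infty$ such that $N_M'=N_M/\m_\Lambda^{k_M}N_M$ is free over $\Lambda/\m_\Lambda^{k_M}$. The Koszul complex $C_M$ of the operators $x_i\otimes1-1\otimes x_i$ on $P\otimes_\Lambda N_M'$ is a free resolution of $N_M'$ over $P/\m_\Lambda^{k_M}P$, in degrees $0,\dots,e$.

Let $C$ be the inverse limit over $k$ of the ultraproducts of the complexes $C_M/\m_P^k$. These ultraproducts are flat, hence free, over the finite rings $P/\m_P^k$, and they are compatible under reduction. So each term $C_i$ is the completion of a free $P$-module, and in particular it is flat. Passing to the limit in maps and homotopies at finite level gives three facts:
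\begin{itemize}
\item $H_0(C)$ surjects onto $P/\fp$;
\item each element of $\fa$ acts null-homotopically on $C$;
\item $\bar\fa C_0\subset\varpi C_0+\partial C_1$.
\end{itemize}

The ring $P_\fp$ is regular of dimension $d+e$. So there are $f_1,\dots,f_e\in\fa$ which form a regular sequence in $P_\fp$. Choose homotopies with $\partial h_i+h_i\partial=f_i$. Choose $c_0\in C_0$ mapping to $1\in P/\fp$, and put $c_i=h_ic_{i-1}$ and $C^{[i]}=C\otimes_PP_\fp/(f_1,\dots,f_i)$. By flatness there are exact sequences
\[0\to C^{[i-1]}\xrightarrow{f_i}C^{[i-1]}\to C^{[i]}\to0 .\]
Inductively, $c_i$ is a cycle in $C^{[i]}$, and the connecting map sends its class to that of $c_{i-1}$. The class of $c_0$ is nonzero, so $c_e\neq0$ in $C^{[e]}_e$.

Let $J$ be the kernel of $P\to P_\fp/(f_1,\dots,f_e)$. Then $c_e\notin JC_e$. By the Artin--Rees lemma, some coordinate map $\ell:C_e\to P/J$ has $\ell(c_e)\neq0$. Modulo $J$ the $h_i$ anticommute with $\partial$, and $C_{e+1}=0$. Hence $\ell h_e\cdots h_1$ kills $\partial C_1$. Its image is thus a nonzero ideal $I$ of $P/J$ which is a quotient of $H_0(C)$. In particular, $\fa I=0$ and $\bar\fa I\subset\varpi I$.

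Let $\fq$ be an associated prime of $I$. It contains $\fa$, and it is associated to the complete intersection $P_\fp/(f_1,\dots,f_e)$. So $\fq\subset\fp$ and $\dim(P/\fq)_\fp=d$. Since $I$ is finitely generated, its fibre at any prime containing $\fq$ is nonzero. If the prime also contains $\varpi$, then $\bar\fa$ kills this fibre, and so $\bar\fa$ lies in the prime.
\end{proof}

\section{Global applications}\label{s:glob}
We recall the spaces of modular forms in \S\ref{ss:forms} and produce a first strongly irreducible lift in \S\ref{ss:first}. The last two subsections prove Theorems~\ref{B} and~\ref{A}.

\subsection{Automorphic forms on unitary groups}\label{ss:forms}
Let $U=U^pK$ be a sufficiently small level, and let $S(U,V)$ be the space of modular forms of \cite[\S7.1]{EGH}. Here $V$ is a finitely generated $\cO$-module with a continuous $K$-action. Let $S(U,V)_{\rbar}$ be the localisation at the maximal ideal attached to $\rbar$ in \cite[\S4.2]{EGH}. It is an exact functor of $V$, and $\sigma\in W(\rbar)$ means that $S(U,\sigma)_{\rbar}\neq0$ for some $U$.

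The space $S(U,V(\lambda,\tau))_{\rbar}\otimes\overline\Q_p$ is a direct sum of Hecke eigenspaces. To each of them is attached a semisimple representation $r$ of $G_F$, namely the dual of the one in \cite[Thm.~7.2.1]{EGH}. It satisfies $r^c\cong r^\vee\varepsilon^{n-1}$ and local-global compatibility at split places. It is unramified at the places away from $p$ where $U$ is hyperspecial (see \cite[Cor.~5.3]{Lab} and \cite[Thm.~2.1.1]{BLGGT}). By the tame inertial local Langlands correspondence \cite[\S2.5]{LLHLM23}, it has type $(\lambda,\tau)$ above $p$. We call $r$ an \emph{automorphic lift of type} $(\lambda,\tau)$ and level $U$. Since $\rbar$ is semisimple, rescaling a suitable basis gives a model of $r$ over $\overline\Z_p$ whose reduction is $\rbar$ itself.

The localised Hecke algebras of weight zero are reduced and carry pseudocharacters interpolating the $\tr r$. Their inverse limit over all levels at $p$ acts on every $S(U,V)_{\rbar}$. Hence the universal deformation ring of $\tr\rbar$ acts on $S(U,V)_{\rbar}$, functorially in $V$.

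\begin{lem}\label{model}
Let $r$ be a strongly irreducible automorphic lift.
\begin{enumerate}
\item For large $E$, it extends to $r_0:G_{F^+}\to\cG_n(\cO)$ with $\rbar_0|_{G_F}=\rbar$. For $v|\infty$, the invariants of $G_v$ in $\ad r_0$ have rank $\binom n2$.
\item For finite $v\nmid p$, we have $H^2(G_v,\ad r_0\otimes E)=0$.
\item The restriction $r|_{G_{F(\mu_{p^\infty})}}$ is strongly irreducible, and its image contains an element with distinct eigenvalues.
\end{enumerate}
\end{lem}
\begin{proof}
As $r$ is irreducible, it comes from a cuspidal representation of $\GL_n(\mathbb A_F)$. So it is pure at all finite places away from $p$ \cite{Car}, and (ii) follows by local duality. The pairing expressing its conjugate self-duality is symmetric \cite{BC}. By \cite[\S2.1]{CHT}, part (i) will follow if we find a self-dual stable lattice with semisimple reduction.

Take any stable lattice with semisimple reduction; its dual is another. Choose a basis $e_i$ of the first such that multiples $a_ie_i$ form a basis of the second, and consider the span of the $\sqrt{a_i}\,e_i$. The absolute value of a matrix entry in this basis is the geometric mean of its absolute values in the other two. It follows that the new lattice is independent of the choice of basis, hence self-dual, and that it is stable. It also follows that the Jacobson radical of $\cO[r(G_F)]$ kills its reduction, which is therefore semisimple.

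For (iii), let $H$ be the identity component of the Zariski closure of $r(G_F)$. It is irreducible, so it agrees with its derived group up to scalars. It contains elements with distinct eigenvalues by Sen's theorem, because the Hodge--Tate weights are distinct. Finally, the Zariski closure of the image of any open subgroup of $G_{F(\mu_{p^\infty})}$ contains the derived group of $H$.
\end{proof}

\subsection{A strongly irreducible lift}\label{ss:first}
The density argument in the next proof is of the kind used in \cite{EP}.

\begin{prop}\label{first}
If $\rbar$ is modular, then it has a strongly irreducible automorphic lift of some type $(\lambda,\tau)$ with $\tau$ regular.
\end{prop}
\begin{proof}
Fix a level $U$ at which $\rbar$ is modular. Polynomial functions are dense in the continuous functions on $K$. So every finite $\cO[K]$-module is a subquotient of a lattice in an algebraic representation. For any $\tau$, a finite module $V$ is a quotient of $(V\otimes V(0,\tau)^*)\otimes V(0,\tau)$, where $*$ denotes the $\cO$-dual. It is therefore a subquotient of a lattice in a sum of representations $V_\lambda\otimes\sigma(\tau)$.

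Consequently, a polynomial in traces which vanishes at all automorphic lifts of level $U$ and inertial type $\tau$ kills every $S(U,V)_{\rbar}$. It then vanishes at all automorphic lifts of level $U$. Taking the polynomial $1$, we see that every tame $\tau$ occurs, for some $\lambda$.

Fix $v|p$, and let $q$ be the cardinality of its residue field. Take a lift $r'$ whose inertial type at $v$ is a sum of distinct characters that extend to $G_v$. Let $\chi\ne1$ be an unramified character of $G_v$ with $\chi^n=1$. Comparing Weil--Deligne representations shows that the semisimplification of $r'|_{G_v}$ is not isomorphic to its twist by $\chi$. So there is $g_\chi\in G_v$ with $\chi(g_\chi)\neq1$ and $\tr r'(g_\chi)\neq0$.

Now take a regular $\tau$ with $\tau_v=\bigoplus_{i<n}\theta^{q^i}$, where $\theta$ has order $q^n-1$. By the above, there is an automorphic lift $r$ of inertial type $\tau$ with $\prod_\chi\tr r(g_\chi)\neq0$. The representation $r|_{G_v}$ is irreducible, since its Weil--Deligne representation is.

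Suppose that $r$ is not strongly irreducible. Its Hodge--Tate weights are distinct, so it is induced, by Clifford theory. Then $r|_{G_v}$ is induced from an extension of degree $k>1$ dividing $n$. This extension is totally ramified, since otherwise $r|_{G_v}\cong r|_{G_v}\otimes\chi$ for some $\chi$ as above. Hence $\tau_v$ is stable under twisting by a character of order $k$. But the ratio of two distinct characters in $\tau_v$ has order greater than $q$, and $q>n$. This is a contradiction.
\end{proof}

\subsection{Modularity of the family}
\begin{proof}[Proof of Theorem~\ref{B}]
Let $r_0$ be the model of the given lift provided by Lemma~\ref{model}, and let $U$ be its level. Choose $S$ as in Section~\ref{s:fam}, so large that $U$ is hyperspecial outside $S$. The assumptions of that section hold by (H) and Lemma~\ref{model}. Let $\Spec A_1$ be a reduced irreducible component of $\Spec R_p^{\lambda,\tau}$ through $r_0$. We show that it has the required property.

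\emph{Step 1: auxiliary primes.} Apply Theorem~\ref{family}, with $\rho_v$ universal for $v|p$ and constant for the other $v\in S$. We obtain $A$, $T_M$ and $r_M$.

Put $X_k=\ad r_0/\varpi^k$. Choose $g_0\in G_{F(\mu_{p^\infty})}$ and $a\geq1$ such that the characteristic polynomial of $r_0(g_0)$ has nonzero discriminant modulo $\varpi^a$. Let $H'=G_{F(\mu_{p^M})}$, and let $H\subset H'$ be the kernel of $r_0\bmod\varpi^a$. Consider the linear forms
\[H^1(G_{S\cup T_M},X_M(1))\to\cO/\varpi^M,\qquad\psi\mapsto\tr(\psi(g)r_0(g))\qquad(g\in g_0H).\]
The index $[H':H]$ is bounded. So Lemmas~\ref{exact}, \ref{carayol} and~\ref{model}(iii) show that their common kernel has bounded exponent. The source has boundedly many generators, by Lemma~\ref{exact}. Hence the common kernel has bounded length, and by Nakayama's lemma boundedly many of the forms span the rest.

By Chebotarev, we obtain a set $Q_M$ of boundedly many $M$-split places outside $T_M$ with the following two properties, uniformly in $k\le M$.
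\begin{itemize}
\item The classes in $H^1(G_{S\cup T_M},X_k(1))$ that are trivial at $Q_M$ form a module of length $O(1)$.
\item For $q\in Q_M$, the module $H^0(G_q,X_k(1))$ has length at most $nk+O(1)$.
\end{itemize}
The first uses left exactness, and the second uses the bound on the discriminant. Restricting to almost all $M$, we may assume that $t=\#T_M$ and $b=\#(T_M\cup Q_M)$ are constant. Number these places from $1$ to $b$, with $T_M$ first.

\emph{Step 2: passage to the limit.} Let $L_0$ be the field cut out by $\rbar_0$ and $\mu_p$. Let $\Gamma_M$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $L_0$ unramified outside $S\cup T_M\cup Q_M$, and define $\Gamma_0$ in the same way using $S$. The group $\Gamma_M$ is generated by lifts of suitable generators of $\Gamma_0$ and by the inertia groups at the new places of $L_0$. So there is a free profinite group $\Phi$ of finite rank with surjections $\Phi\to\Gamma_M$ whose composite with $\Gamma_M\to\Gamma_0$ is independent of $M$. We may arrange that fixed elements $\gamma_1,\dots,\gamma_b\in\Phi$ map to the chosen generators of inertia.

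Let $\Gamma$ be the quotient of $\Phi$ by the limit of the kernels. For finite $v\in S$, choose $\Phi_v\to G_v$ as in Section~\ref{s:local}, and lift $G_v\to\Gamma_M$ to $j_{v,M}:\Phi_v\to\Phi$. The limit $j_v$ induces a map $G_v\to\Gamma$. Similarly, the Frobenius elements have limits $\phi_i\in\Gamma$. Since the places are $M$-split, $\phi_i$ commutes with $\gamma_i$ in $\Gamma$.

Let $R$ be the universal lifting ring of $\rbar_0:\Gamma\to\cG_n(\F)$, and put $R^{\lambda,\tau}=R\otimes_{R_p}R_p^{\lambda,\tau}$. The $r_M$ converge to a representation $r_A:\Gamma\to\cG_n(A)$ with properties (i) and (ii) of Theorem~\ref{family}. It defines a map $R^{\lambda,\tau}\to A$, under which $\ft$ pulls back to the point $x$ given by $r_0$.

Let $\Phi^0\subset\Phi$ be the subgroup fixing $F$, and let $P$ be the universal deformation ring of $\tr\rbar$ on $\Phi^0$. There is a map $P\to R$, and we let $\fp$ be the prime below $x$.

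Define $U_M\subset U$ by replacing the factor at each of the $b$ places by the kernel of the natural map from the Iwahori subgroup onto $(\Z/p^M)^n$. Put
\[\fa(V)=\lim\Ann_PS(U_M,V)_{\rbar}.\]

\emph{Step 3: local-global compatibility.} Let $\tau'$ be regular, and let $y$ be a prime of $R$ containing $\fa(V(\lambda',\tau'))$ at which the representation of $\Phi^0$ is absolutely irreducible. We claim that $R_p\to R/y$ factors through $R_p^{\lambda',\tau'}$. If not, Lemma~\ref{traces} gives $v|p$ and $\Theta$ with $\Theta(j_v)\notin y$. But $\Theta(j_{v,M})$ vanishes at every automorphic lift of level $U_M$ and type $(\lambda',\tau')$. So its limit $\Theta(j_v)$ lies in $\fa(V(\lambda',\tau'))$, a contradiction.

\emph{Step 4: an upper bound.} Let $D$ be the completed local ring of $R^{\lambda,\tau}$ at $x$. We claim that $\dim D\le n^2+nb$, and that an ideal $J$ with $\dim D/J=n^2+nb$ is nilpotent.

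Let $\Sigma$ index the groups $G_v$ for finite $v\in S$, together with the groups $\langle\phi_i,\gamma_i\rangle$ for $i\le t$. Adding a framing for each element of $\Sigma$ gives a power series ring $D^\square$ over $D$ in $n^2\#\Sigma$ variables. It is an algebra over the completed tensor product $D^{\mathrm{loc}}$ of the following local rings at $r_0$.
\begin{itemize}
\item For $v|p$, we take that of $R_v^{\lambda,\tau}$, which is formally smooth.
\item For the other $v\in S$, we take that of the unrestricted lifting ring. It is formally smooth of dimension $n^2$, by Lemma~\ref{model}(ii).
\item For $i\le t$, we take that of the scheme of commuting pairs $(Y_i,Z_i)=(r(\phi_i),r(\gamma_i)-1)$ at $(r_0(\phi_i),0)$. This scheme is geometrically irreducible of dimension $n^2+n$ \cite{Ger}.
\end{itemize}
Thus $\dim D^{\mathrm{loc}}=n^2\#\Sigma+[F^+:\Q]\binom n2+nt$.

Any power series ring over $D^{\mathrm{loc}}$ has irreducible spectrum. To see this, first complete in all the variables except the $Z_i$. The result is graded by degree in the $Z_i$, and it is flat over the product of the commuting schemes. So its generic points lie in the locus where each $Y_i$ has distinct eigenvalues. That locus is a vector bundle over an irreducible scheme. The reduced ring is therefore a graded domain, and its completion is again a domain.

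The tangent space of $D^\square$ relative to $D^{\mathrm{loc}}$ consists of the tuples $(\xi,(\alpha_v)_{v\in\Sigma})$, where $\xi\in Z^1(\Gamma,\ad r_0\otimes E)$ restricts at $v$ to the coboundary of $\alpha_v$. Consider the finite module of such tuples with coefficients in $X_k$. For almost all $M$, it embeds in the corresponding module for $\Gamma_M$. Apply the Greenberg--Wiles formula with the zero condition at $S\cup T_M$ and no condition at $Q_M$. The $\alpha_v$ cancel the local terms at $\Sigma$. By Step~1 and Lemma~\ref{model}(i), the length is at most $gk+O(1)$, where
\[g=n^2-[F^+:\Q]\tbinom n2+n(b-t).\]
So $D^\square$ is a quotient of a power series ring over $D^{\mathrm{loc}}$ in $g$ variables. That ring has dimension $n^2\#\Sigma+n^2+nb$, which proves the claim.

\emph{Step 5: comparison with traces.} Put $V=V(\lambda,\tau)$. We claim that for every prime $\fq$ of $P$ with $\fa(V)\subset\fq\subset\fp$,
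\begin{equation}\label{dims}
\dim D/\fq D\ge n^2+\dim(P/\fq)_\fp .
\end{equation}
Let $B$ be the completion of $(P/\fq)_\fp$. By passage to the limit, its pseudocharacter factors through the image $\Gamma^0$ of $\Phi^0$ in $\Gamma$, and it is conjugate self-dual. By \cite{Rou} it is the trace of a lift $r$ of $r_0|_{\Gamma^0}$. The entries of $r$ are linear combinations of traces, so $r$ is continuous over each artinian quotient of $B$.

Fix $c\in\Gamma\smallsetminus\Gamma^0$. By \cite{Cyl}, there is a lift $\tilde c\in\cG_n(B)$ of $r_0(c)$, with the right multiplier, which conjugates $r(g)$ to $r(cgc^{-1})$. The element $\tilde c^2r(c^2)^{-1}$ is a scalar congruent to $1$. It commutes with $\tilde c$, which inverts scalars, so it equals $1$. Thus $r$ extends to $\Gamma$.

Conjugating $r$ by a generic matrix $1+Y$ gives a map $\widehat R_x/\fq\widehat R_x\to B[[Y]]$. This is surjective, because $B$ is topologically generated by traces and $H^0(\Gamma,\ad r_0)=0$. Finally, Step~3 shows that the kernel of $\widehat R_x/\fq\widehat R_x\to D/\fq D$ is nilpotent. This proves \eqref{dims}. Together with Step~4, it gives $\dim(P/\fa(V))_\fp\le nb$.

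\emph{Step 6: patching.} Put $N_M=S(U_M,V)_{\rbar}$. It satisfies (P1), since $r_0$ occurs at level $U$. As $U$ is sufficiently small, the diamond operators make $N_M$ a free module over
\[\cO[(\Z/p^M)^{nb}]=\cO[[y_{il}]]/\big((1+y_{il})^{p^M}-1\big)\qquad(i\le b,\ l\le n).\]
The ring $\cO[[y_{il}]]$ is finite free over the power series ring $\Lambda$ on the $nb$ elementary symmetric functions of the tuples $(y_{i1},\dots,y_{in})$. So (P2) holds.

An irreducible smooth representation containing an Iwahori eigenvector with a tame character embeds in a corresponding principal series (see the proof of \cite[Prop.~2.4.1]{EGH}). By local-global compatibility, for suitably normalised $y_{il}$, the characteristic polynomial of $\gamma_i-1$ acts on $N_M$ as $\prod_l(X-y_{il})$. The action of $\Lambda$ is therefore induced by a map $\Lambda\to P$ that is independent of $M$. It sends the variables into $\fp$, since $r_0(\gamma_i)=1$.

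Proposition~\ref{patch} now gives a prime $\fq$. By \eqref{dims} and Step~4, $\fq D$ is nilpotent. So $\fq$ maps into every prime of $R^{\lambda,\tau}$ contained in $x$. The ring $A$ is finite and flat over the domain $A_1$, and $\ft$ is its only prime above the point $r_0$ of $\Spec A_1$. Hence every minimal prime of $A$ lies in $\ft$, and so $\fq$ maps into every prime of $A$. We conclude that \emph{every prime of $A$ containing $\varpi$ contains the image of $\fa(V/\varpi)$.}

\emph{Step 7: conclusion.} Let $z$ be a non-closed point of $\Spec A_1/\varpi$, and let $y$ be a prime of $A$ above it. By exactness, $\fa(V/\varpi)$ contains the product of the ideals $\fa(\sigma)$, taken over the constituents of $V/\varpi$ with multiplicity. So $y$ contains $\fa(\sigma)$ for some $\sigma\in\JH(\lambda,\tau)$. In particular $\fa(\sigma)\neq P$, so $\sigma\in W(\rbar)$.

As $z$ is not closed, $y\not\supset\ft$. By Theorem~\ref{family}(ii), Nakayama's lemma and the inequality $p>n$, the $A$-span of the matrices $r_A(g^{n!})$, $g\in\Phi^0$, contains $\Mat_n(\ft)$. So $r_A|_{\Phi^0}$ is absolutely irreducible at $y$, and there are $g_1,\dots,g_{n^2}\in\Phi^0$ such that
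\[\delta=\det\big(\tr(g_i^{n!}g_j^{n!})\big)_{i,j}\in P\]
is nonzero at $y$.

Suppose that $\sigma\in\JH(\lambda',\tau')$ with $\tau'$ regular. Then $\fa(V(\lambda',\tau'))\subset\fa(\sigma)$, so $y$ contains this ideal. Above $p$, the representation $r_A$ is strictly conjugate to the universal one over $A_1$. Thus Step~3 gives (i). Moreover $\delta\notin\fa(V(\lambda',\tau'))$, so $\delta$ is nonzero at some automorphic lift of type $(\lambda',\tau')$. The $n!$-th powers in the image of this lift span the matrix algebra, so it is irreducible and not induced. Its Hodge--Tate weights are distinct, so it is strongly irreducible. This proves (ii).
\end{proof}

\subsection{The main theorem}
\begin{proof}[Proof of Theorem~\ref{A}]
Suppose that $\sigma\in W(\rbar)\cap\JH(0,\tau)$. By exactness, $\rbar$ has an automorphic lift of type $(0,\tau)$, and so the $\rhobar_v$ have lifts of this type. Theorem~\ref{local}(iii) gives $W(\rbar)\subset W^?(\rbar)$.

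Let $W'$ be the set of $\sigma\in W(\rbar)$ such that $\rbar$ has a strongly irreducible automorphic lift of type $(0,\tau)$ for every regular $\tau$ with $\sigma\in\JH(0,\tau)$. Both assertions of the theorem follow if $W'=W^?(\rbar)$. Genericity implies (H), so $W'$ is nonempty by Proposition~\ref{first} and Theorem~\ref{B}. By Proposition~\ref{connect}, it suffices to show that if $\sigma\in W'$ and $\sigma'\in W^?(\rbar)$ are outer factors of a common type $\tau$, then $\sigma'\in W'$.

Since $\sigma\in W'$, Theorem~\ref{B} applies to $(0,\tau)$. By Theorem~\ref{local}(i) and (ii), the component that it provides is all of $\Spec R_p^{0,\tau}$, and so it contains $z_{\sigma'}$. We obtain a weight $\kappa\in W'\cap\JH(0,\tau)$ such that $z_{\sigma'}\in\Spec R_p^{0,\tau'}$ for all regular $\tau'$ with $\kappa\in\JH(0,\tau')$.

Let $\tau'$ be a type of which $\kappa$ is an outer factor. It is relevant, since $\kappa\in W^?(\rbar)$. So $\sigma'\in\JH(0,\tau')$ by Theorem~\ref{local}(ii). Proposition~\ref{isolate} now shows that $\sigma'=\kappa\in W'$.
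\end{proof}

\begin{thebibliography}{LLHLM25}
\bibitem[BC]{BC} J.~Bella\"iche, G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem[BGK]{BGK} B.~Bhatt, T.~Gee, M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BLGHT]{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).
\bibitem[BLHL]{BLHL} R.~Bartlett, B.~V.~Le Hung, B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.
\bibitem[Car]{Car} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
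\bibitem[CG]{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[Che]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[CHT]{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Cyl]{Cyl} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[DT]{DT} A.~Dotto, J.~Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[EGH]{EGH} M.~Emerton, T.~Gee, F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).
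\bibitem[EP]{EP} M.~Emerton, V.~Pa\v sk\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).
\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare, S.~Patrikis, \emph{Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022).
\bibitem[Ger]{Ger} M.~Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. 73 (1961).
\bibitem[Her]{Her} F.~Herzig, \emph{The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. 149 (2009).
\bibitem[HR]{HR} S.~Hamblen, R.~Ramakrishna, \emph{Deformations of certain reducible Galois representations II}, Amer. J. Math. 130 (2008).
\bibitem[Kis]{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
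\bibitem[Lab]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.
\bibitem[LLH]{LLH} D.~Le, B.~V.~Le Hung, \emph{The weight part of Serre's conjecture over CM fields}, arXiv:2501.02382.
\bibitem[LLHL]{LLHL} D.~Le, B.~V.~Le Hung, B.~Levin, \emph{Weight elimination in Serre-type conjectures}, Duke Math. J. 168 (2019).
\bibitem[LLHLee]{LLHLee} D.~Le, B.~V.~Le Hung, H.~Lee, \emph{Serre weight conjectures for $\mathrm{GSp}_4$}, arXiv:2510.04805.
\bibitem[LLHLM18]{LLHLM18} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, \emph{Potentially crystalline deformation rings and Serre weight conjectures: shapes and shadows}, Invent. Math. 212 (2018).
\bibitem[LLHLM20]{LLHLM20} \bysame, \emph{Serre weights and Breuil's lattice conjecture in dimension three}, Forum Math. Pi 8 (2020).
\bibitem[LLHLM23]{LLHLM23} \bysame, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
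\bibitem[LLHLM24]{LLHLM24} \bysame, \emph{Serre weights for three-dimensional wildly ramified Galois representations}, Algebra Number Theory 18 (2024).
\bibitem[LLHLM25]{LLHLM25} \bysame, \emph{Generic decompositions of Deligne--Lusztig representations}, 2025.
\bibitem[Nek]{Nek} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt, K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[NT]{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pan]{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Rou]{Rou} R.~Rouquier, \emph{Caract\'erisation des caract\`eres et pseudo-caract\`eres}, J. Algebra 180 (1996).
\bibitem[Sch]{Sch} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
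\bibitem[SW]{SW} C.~Skinner, A.~Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Tho]{Tho} J.~Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL(2)$}, arXiv:2608.07186.
\end{thebibliography}
\end{document}
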